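\documentclass[12pt]{amsart}
\usepackage{mathptmx,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Cas}{Cas}
\let\tensor=\otimes
\let\epsilon=\varepsilon
\let\phi=\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

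\begin{document}

\title{The syzygies of algebras of minors and of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_t$ be the algebra generated by the $t$-minors of a generic
$m\times n$ matrix in characteristic $0$. We prove that the minimal
$p$-th syzygies of $A_t$ have degree less than $p+10\sqrt p+2$ for
all $t$, $m$ and $n$. The order $\sqrt p$ is optimal. For
Grassmannians we find the exact bound: a minimal $p$-th syzygy of
degree $p+q>p$ occurs for some Grassmannian if and only if
$p\ge\binom{q+1}2$. In the last section we treat all rational
homogeneous varieties and their Schubert varieties, embedded by
arbitrary ample line bundles. Their minimal $p$-th syzygies have
degree at most $p+\sqrt{30p}$, and all of them have property $N_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic $0$, and
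let $1\le t\le m\le n$. The exterior powers $\bigwedge^t\phi$ of the
linear maps $\phi\colon K^m\to K^n$ are dense in an affine variety
$X_t$, whose orbits and singular locus were determined by Bruns and
Conca \cite{BC}. Its coordinate ring $A_t=A_t(m,n)$ is generated by
the $t$-minors of an $m\times n$ matrix $X$ of indeterminates, and we
give these minors degree $1$. For $t=m$ it is the homogeneous
coordinate ring of $\Grass(t,n)$. Our subject is the shape of the
minimal free resolution of $A_t$.

For a standard graded algebra $A$ set
$$
K_{p,q}(A)=\Tor_p^{\Sym A_1}(A,K)_{p+q},\qquad
d_p(A)=\max\{p+q: K_{p,q}(A)\neq0\}.
$$
So $d_1(A)$ is the highest degree of a minimal defining equation, and
$d_p(A)$ is the highest degree of a minimal $p$-th syzygy. One says
that $A$ has property $N_k$ if $K_{p,q}(A)=0$ for $p\le k$ and
$q\ge2$.

It was suggested in \cite[6.9]{BC} that $d_1(A_t)\le3$. Bruns, Conca
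and Varbaro \cite{BCV} conjectured an explicit list of equations, and
Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS} confirmed
it for $t=2$. The Castelnuovo--Mumford regularity of $A_t$, computed
in \cite{BCV}, bounds all the numbers $d_p(A_t)-p$, but it grows with
the matrix. Our main result determines their order of magnitude,
uniformly in $t$, $m$ and $n$.

\begin{theorem}\label{main1}
Let $p\ge1$.
\begin{itemize}
\item[(a)] If $K_{p,q}(A_t(m,n))\ne0$, then $(q-1)(q-2)<100p$. In
particular
$$
d_p(A_t(m,n))<p+10\sqrt p+2\qquad\text{for all }t,m,n.
$$
\item[(b)] If $2\le t\le m$ and $n$ is sufficiently large, then
$d_p(A_t(m,n))>p+\sqrt{2p}-3/2$.
\end{itemize}
\end{theorem}

The constant $10$ is not meant to be optimal. For $p=1$ the theorem
gives $d_1(A_t)\le12$, and not the value $3$ mentioned above.

For Grassmannians the method does give the optimal bound. Moreover,
it applies to every flag variety $H/P$, where $H$ is a semisimple
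group and $P$ a parabolic subgroup.

\begin{theorem}\label{main2}
Let $H/P$ be embedded by an ample line bundle, and let $B$ be the
homogeneous coordinate ring of $H/P$ or of one of its Schubert
varieties. Suppose that $K_{p,q}(B)\neq0$.
\begin{itemize}
\item[(a)] One has $q^2\le30p$. Thus $d_p(B)\le p+\sqrt{30p}$.
\item[(b)] If all simple factors of $H$ have type $A$, then
$p\ge\binom{q+1}2$. Conversely, every pair with $q\ge1$ and
$p\ge\binom{q+1}2$ occurs for the Pl\"ucker embedding of
$\Grass(t,n)$ if $t\ge2$ and $n$ is sufficiently large.
\item[(c)] If $q\ge2$, then $p>q$. In particular $B$ has property
$N_2$. If in addition $P$ is a Borel subgroup, then
$p>\binom{q+1}2$, and $B$ has property $N_3$.
\end{itemize}
\end{theorem}

The rings $B$ are Koszul \cite{Be,IM}, and therefore $d_p(B)\le2p$ by
a theorem of Backelin and Kempf; see Avramov, Conca and Iyengar
\cite{ACI} for this inequality and its refinements. Property $N_k$
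is known for $k$-th powers of ample line bundles (Manivel \cite{Ma}
in type $A$; see Bruns, Conca and R\"omer \cite{BCR} for Veronese
subalgebras in general), and upper bounds on $k$ for Pl\"ucker
embeddings are given in \cite[Section 3]{EGHP}. Square root growth
can be read off from the classical resolutions of determinantal and
Pfaffian ideals \cite{JPW,We}, which cover $\Grass(2,n)$. Vanishing
theorems for Segre products of projective spaces were proved by
Oeding, Raicu and Sam \cite{ORS}.

The proofs are analytic. We adapt to Koszul homology the method by
which Garland \cite{Ga} proved the vanishing of the cohomology of
$p$-adic lattices (see \cite{BW} for an abstract version). It reduces
the vanishing of $K_{p,q}(A)$ to an eigenvalue estimate on
$A_1\tensor A_q$ in which the Koszul complex no longer appears
(Section \ref{criterion}). For Grassmannians the eigenvalues can be
computed (Section \ref{Pluecker}). The algebra $A_t$ is the part of
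weight $0$ of the coordinate ring of $\Grass(m,m+n)$ for an action of
$K^*$, a point of view found in \cite{Th} and \cite{BCV}. The loss
caused by passing to this part is controlled by an inequality for
random Gelfand--Tsetlin patterns (Section \ref{patterns}), and Theorem
\ref{main1} follows (Section \ref{minors}). Theorem \ref{main2} is
proved in Section \ref{flags}.

\medskip

\noindent\emph{Conventions.}\enspace All our algebras are defined
over $\mathbb Q$, so we may and do assume that $K=\CC$. Inner
products are Hermitian, and a star denotes the adjoint. The
multiplication $A_a\tensor A_b\to A_{a+b}$ is called $\mu$ or
$\mu_{a,b}$, and
$$
Z_q(A)=\Ker(A_1\tensor A_q\to A_{q+1}).
$$
The Segre product $\bigoplus_qA_q\tensor A'_q$ is denoted by
$A\circ A'$.

As in \cite{BC}, $\CC[X]=\bigoplus M_\lambda$ is the multiplicity
free decomposition under $G=\GL_m\times\GL_n$, and the parts of the
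partition $\lambda$ are sizes of minors. Thus $\lambda_1\le m$, and
$M_\lambda$ has the highest weight vector
$\delta_{\lambda_1}\delta_{\lambda_2}\cdots$, where $\delta_\ell$ is
the minor of the first $\ell$ rows and columns. We write $\lambda'$
for the conjugate partition, $s_\lambda$ for the Schur function,
$s_\lambda(1^q)$ for its value at $q$ ones, and
$(a)_\ell=a(a+1)\cdots(a+\ell-1)$.

\section{A vanishing criterion}\label{criterion}

Let $A$ be a standard graded $\CC$-algebra. The space $K_{p,q}(A)$ is
the homology of
$$
\textstyle\bigwedge^{p+1}A_1\tensor A_{q-1}\to\bigwedge^pA_1\tensor
A_q\to\bigwedge^{p-1}A_1\tensor A_{q+1}.
$$
Fix $q\ge2$ and arbitrary inner products on $A_1$, $A_{q-1}$ and
$A_q$. They define an injective map
$$
D=1\tensor\mu_{1,q-1}^*\colon A_1\tensor A_q\to A_1\tensor A_1\tensor
A_{q-1}.
$$
Let $\tau$ exchange the first two factors of the target.

\begin{lemma}\label{Garland}
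Suppose that $\langle\tau Dy,Dy\rangle\le c\|Dy\|^2$ for all
$y\in Z_q(A)$. Then $K_{p,q}(A)=0$ for all $p\ge1$ with $pc<1$.
\end{lemma}

\begin{proof}
We may assume that $c<1$. Let $E=(\Ker\mu_{1,q-1})^\perp$, so that
$W=A_1\tensor E$ is the image of $D$. Let $W_0$ be the orthogonal
complement of the kernel of
$A_1\tensor A_1\tensor A_{q-1}\to A_{q+1}$. This kernel contains
$A_1\tensor\Ker\mu_{1,q-1}$ and the image of $1-\tau$. Hence
$W_0\subset W$, and $\tau$ is the identity on $W_0$.

Let $\tau_W\in\End(W)$ be $\tau$ followed by the orthogonal
projection onto $W$. It is self-adjoint. The subspace $D(Z_q(A))$ has
codimension $\dim A_{q+1}=\dim W_0$ in $W$. By the hypothesis and the
minimax principle, at most $\dim W_0$ eigenvalues of $\tau_W$ exceed
$c$, and $W_0$ accounts for all of them. Therefore
\begin{equation}\label{local}
\langle\tau w,w\rangle\le c\|w\|^2\qquad\text{for all }w\in W\cap
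W_0^\perp.
\end{equation}

Now identify $E$ with $A_q$ by means of $\mu$, and regard exterior
powers as spaces of alternating tensors. Up to a nonzero scalar, the
Koszul differential multiplies the last factor $A_1$ into $A$. So the
cycles in $\bigwedge^pA_1\tensor E$ lie in
$A_1^{\tensor(p-1)}\tensor(W\cap W_0^\perp)$, and the boundaries are
the orthogonal projections to $A_1^{\tensor p}\tensor E$ of the
elements of $\bigwedge^{p+1}A_1\tensor A_{q-1}$.

Let $z$ be a cycle orthogonal to all boundaries. Then $z$ is
orthogonal to $\bigwedge^{p+1}A_1\tensor A_{q-1}$, so its
antisymmetrization in the $p+1$ factors $A_1$ vanishes. As $z$ is
alternating in the first $p$ factors, this means
$z=\sum_{i=1}^p(i,p+1)z$, where $(i,p+1)$ is the transposition of
factors. All $p$ summands have the same inner product with $z$. By
\eqref{local},
$$
\|z\|^2=p\,\langle(p,p+1)z,z\rangle\le pc\|z\|^2,
$$
and $z=0$.
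\end{proof}

An inner product on $A_1$ induces one on every $A_q$: identify $A_q$
with the orthogonal complement of the kernel of
$A_1^{\tensor q}\to A_q$. With these inner products we call $A$ a
\emph{Hermitian algebra}. In this case $A_{a+b}\subset A_a\tensor
A_b$, the map $\mu$ is the orthogonal projection, and $\mu^*$ is the
inclusion. The operator
$$
T=D^*\tau D\in\End(A_1\tensor A_q)
$$
is self-adjoint, and it is the identity on $A_{q+1}=Z_q(A)^\perp$.
Its eigenvalues on $Z_q(A)$ will be called \emph{nontrivial}.

\begin{definition}
Let $k\ge0$ be a real number. A Hermitian algebra has \emph{level at
most $k$} if for every $q\ge2$ the nontrivial eigenvalues $\theta$ of
$T$ satisfy
$$
-\frac1q\le\theta\le\frac{k+1}{q(q+k)}.
$$
\end{definition}

The upper bound increases with $k$ and lies between $1/q^2$ and
$1/q$.

\begin{corollary}\label{level}
Let $A$ and $A'$ have level at most $k$.
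\begin{itemize}
\item[(1)] If $K_{p,q}(A)\ne0$, then $q(q+k)\le(k+1)p$.
\item[(2)] $A\circ A'$ has level at most $k$.
\end{itemize}
\end{corollary}

\begin{proof}
Since $K_{0,q}(A)=0$ for $q>0$, (1) is clear if $p=0$ or $q\le1$.
Otherwise it follows from Lemma \ref{Garland}. The operator $T$ of
$A\circ A'$ is the tensor product of those of $A$ and $A'$. Each of
its nontrivial eigenvalues is a nontrivial eigenvalue of one factor
or a product of two such. In the second case its absolute value is at
most $1/q^2$.
\end{proof}

\section{Analysis of the Pl\"ucker algebra}\label{Pluecker}

Let $R$ be the algebra generated by the maximal minors of a generic
$m\times(m+n)$ matrix. We call it a \emph{Pl\"ucker algebra}.
Specializing the matrix to $(I_m\,|\,X)$ identifies $R_q$ with the
subspace of $\CC[X]$ spanned by the products of $q$ minors of $X$ of
arbitrary sizes, the empty minor $1$ included. The group $\GL_{m+n}$
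acts on $R_q$. Its Levi subgroup $G$ acts in the usual way, up to a
character depending only on $q$, and the unipotent radical of one of
the corresponding parabolic subgroups acts by the translations
$X\mapsto X+C$.

We make $R$ a Hermitian algebra by declaring the minors of $X$ an
orthonormal basis of $R_1$. The inner products are invariant under
the unitary group, so $\mu^*$ is $\GL_{m+n}$-equivariant and the
$M_\lambda$ contained in $R_q$ are mutually orthogonal. Let
$\Pi_\lambda$ denote the orthogonal projection onto $M_\lambda$. The
next lemma rests on a classical expansion of reproducing kernels; see
\cite{FK}.

\begin{lemma}\label{kernels}
\begin{itemize}
\item[(1)] $R_q$ is the sum of the $M_\lambda$ for which $\lambda$
has at most $q$ parts.
\item[(2)] In $R_q$ one has $\|\delta_\ell\|^2=\ell!/(q)_\ell$.
\item[(3)] The operator
$\mu_{a,b}(\Pi_\nu\tensor\Pi_\xi)\mu_{a,b}^*$ acts on
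$M_\lambda\subset R_{a+b}$ as the scalar
$$
c_{\nu\xi}^\lambda\,\frac{s_\nu(1^a)\,s_\xi(1^b)}{s_\lambda(1^{a+b})},
$$
where $c^\lambda_{\nu\xi}$ is the Littlewood--Richardson coefficient.
\end{itemize}
\end{lemma}

\begin{proof}
An operator $F$ on $R_q$ is determined by its \emph{symbol}
$\sum_i(Ff_i)(X)\overline{f_i(Y)}$, where $(f_i)$ is an orthonormal
basis. The symbol of $\mu(F\tensor F')\mu^*$ is the product of the
symbols of $F$ and $F'$. By the Cauchy--Binet formula the identity of
$R_1$ has the symbol $\det(I+XY^*)$. Since $\mu\mu^*=1$, the identity
of $R_q$ has the symbol
$$
\det(I+XY^*)^q=\sum_\lambda s_\lambda(1^q)\,s_{\lambda'}(XY^*).
$$
This is the dual Cauchy formula for the eigenvalues of $XY^*$. The
entries of the matrix obtained by applying the Schur functor with
character $s_{\lambda'}$ to $X$ span $M_\lambda$, and so
$s_{\lambda'}(XY^*)\in M_\lambda\tensor\overline{M_\lambda}$. This
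proves (1) and shows that the term indexed by $\lambda$ is the symbol
of $\Pi_\lambda$. For $\lambda=(\ell)$ this term is
$\frac{(q)_\ell}{\ell!}\sum\delta(X)\overline{\delta(Y)}$, summed
over the $\ell$-minors $\delta$, which gives (2). Finally (3) follows
from $s_{\nu'}s_{\xi'}=\sum_\lambda c_{\nu\xi}^\lambda s_{\lambda'}$.
\end{proof}

Besides $T$ we need, for $q\ge3$, the equivariant map
$$
U=(\mu_{1,2}\tensor1)(1\tensor\mu_{2,q-2}^*)\colon R_1\tensor R_q\to
R_3\tensor R_{q-2}.
$$

\begin{proposition}\label{eigen}
\begin{itemize}
\item[(1)] The nontrivial eigenvalues of $T$ on $R_1\tensor R_q$ are
the numbers $(-1)^\ell\ell!/(q)_\ell$, $\ell=1,\dots,m$. In
particular $R$ has level at most $1$.
\item[(2)] For $q\ge5$ and $y\in Z_q(R)$ one has
$$
\langle Ty,y\rangle\le\frac{12}{(q-1)(q-2)}\,\|Uy\|^2.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $a,b\ge1$ and $a+b=q+1$. We regard the elements of
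$R_a\tensor R_b$ as polynomials in two matrices $X$ and $Y$. A
highest weight vector for $\GL_{m+n}$ is invariant under simultaneous
translation. It therefore has the form $F(X-Y)$, where $F\in R_a$ is
a highest weight vector for $G$. Since $\CC[X]$ is multiplicity free,
it is determined by its weight up to a scalar. The elements
$\phi_\ell=\delta_\ell(X-Y)$, $\ell=0,\dots,m$, lie in
$R_a\tensor R_b$ by Laplace expansion, and for $a=1$ there are no
other highest weight vectors. Hence
$R_1\tensor R_q=L_0\oplus\dots\oplus L_m$, where $L_\ell$ is the
irreducible module generated by $\phi_\ell$, and
$Z_q(R)=L_1\oplus\dots\oplus L_m$.

Fix $\ell$. By equivariance there are scalars with
$T\phi_\ell=\theta\phi_\ell$, $U\phi_\ell=u\phi_\ell$ and
$U^*\phi_\ell=u'\phi_\ell$. Set $n_a=\ell!/(a)_\ell$, so that
$n_1=1$. By Lemma \ref{kernels}(2), in $R_a\tensor R_b$ we have
$$
\langle\phi_\ell,\delta_\ell\tensor1\rangle=n_a,\qquad
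\langle\phi_\ell,1\tensor\delta_\ell\rangle=(-1)^\ell n_b.
$$
From $\mu^*(1)=1\tensor1$ we get
$$
T(\delta_\ell\tensor1)=1\tensor\delta_\ell,\qquad
U^*(1\tensor\delta_\ell)=1\tensor\delta_\ell,\qquad
U(\delta_\ell\tensor1)=\delta_\ell\tensor1.
$$
Pairing these three equations with $\phi_\ell$ yields
\begin{equation}\label{theta}
\theta=(-1)^\ell n_q,\qquad u\,n_{q-2}=n_q,\qquad u'=n_3.
\end{equation}
This proves (1), because $\ell!/(q)_\ell$ decreases with $\ell$.
It also shows that
$$
T=(-1)^\ell\frac{(3)_\ell}{(q-2)_\ell}\,U^*U\qquad\text{on }L_\ell.
$$
For $q\ge5$ the fraction does not increase with $\ell$, and for
$\ell=2$ it is $12/((q-1)(q-2))$. This proves (2).
\end{proof}

\section{Gelfand--Tsetlin patterns}\label{patterns}

Let $q\ge2$ and let $\lambda=(\lambda_1,\dots,\lambda_q)$ be a
partition, zeros being allowed. A \emph{pattern} is an array of
integers $x_{ri}$, $1\le i\le r\le q$, such that
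$x_{r+1,i}\ge x_{ri}\ge x_{r+1,i+1}$. Its $q$-th row is the top row.
There are $s_\lambda(1^q)$ patterns with top row $\lambda$. We choose
one of them uniformly at random, and write $\PP_\lambda$ and
$\EE_\lambda$ for probability and expectation. Row $a$ equals $\nu$
with probability
$s_\nu(1^a)s_{\lambda/\nu}(1^{q-a})/s_\lambda(1^q)$. So summation
over $\xi$ in Lemma \ref{kernels}(3) shows that
\begin{equation}\label{prob}
\mu_{a,q-a}(\Pi_\nu\tensor1)\mu_{a,q-a}^*\quad\text{acts on
$M_\lambda$ as}\quad\PP_\lambda(\text{row $a$ equals $\nu$}).
\end{equation}

We want to compare the bottom entry $x=x_{11}$ with the gap
$g=x_{21}-x_{22}$ of the second row. A nonnegative sequence $N(k)$ is
called \emph{log-concave} if its support is an interval and
$N(k-1)N(k+1)\le N(k)^2$ for all $k$. The next lemma is a variant of
an inequality of Daykin, Daykin and Paterson \cite{DDP}.

\begin{lemma}\label{logconc}
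The sequences $\PP_\lambda(x=k)$ and $\PP_\lambda(g=k)/(k+1)$,
$k\in\NN$, are log-concave.
\end{lemma}

\begin{proof}
Let $\GG$ be the set of patterns whose top row lies in
$\lambda+\ZZ(1,\dots,1)$. It is a distributive lattice under
entrywise minimum and maximum. Fix two positions, and let $\GG(i,j)$
be the finite subset of $\GG$ in which they carry the entries $i$ and
$j$. Adding a constant to all entries shows that
$\#\GG(i,j)=N(i-j)$, where $N(k)$ counts the patterns with top row
$\lambda$ whose two entries differ by $k$. For $k<l$ we have
$$
\GG(l,0)\wedge\GG(k+1,1)\subset\GG(k+1,0),\qquad
\GG(l,0)\vee\GG(k+1,1)\subset\GG(l,1).
$$
Daykin's inequality \cite{Da} states that
$\#I\cdot\#J\le\#(I\wedge J)\cdot\#(I\vee J)$ for finite subsets
$I,J$ of a distributive lattice. Hence $N(k)N(l)\le N(k+1)N(l-1)$ for
$k<l$, and $N$ is log-concave.

For the first sequence take the bottom position and a position in the
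top row. For the second, apply the same argument to patterns without
their bottom row and to the two positions of row $2$. Such a
truncated pattern with gap $k$ has exactly $k+1$ completions.
\end{proof}

\begin{proposition}\label{GT}
If $|\lambda|=tq$ for an integer $t$, then
$$
\EE_\lambda\frac1{g+2}\le\sqrt{2\pi e}\;\PP_\lambda(x=t).
$$
\end{proposition}

\begin{proof}
We compare both sides with the variance $\sigma^2$ of $x$. Let $w_r$
be the sum of row $r$ minus the sum of row $r-1$, so that $w_1=x$.
The generating function of $(w_1,\dots,w_q)$ is $s_\lambda$. Hence
the distribution of this vector is symmetric, and its sum is the
constant $tq$. It follows that $\EE_\lambda x=t$ and that $w_1$ and
$w_2$ have covariance $-\sigma^2/(q-1)\le0$. Given row $2$, the
difference $w_1-w_2$ is uniformly distributed on
$\{-g,-g+2,\dots,g\}$. Therefore
\begin{equation}\label{var}
2\sigma^2\le\EE_\lambda(w_1-w_2)^2=\tfrac13\,\EE_\lambda\,g(g+2).
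\end{equation}

Set $\epsilon=\EE_\lambda(1/(g+2))$ and
$v(k)=\PP_\lambda(g=k)/(\epsilon(k+2))$. Then $v$ is a probability
distribution on $\NN$, and its mean $a$ satisfies $a+2=1/\epsilon$.
It is log-concave by Lemma \ref{logconc}, since $(k+1)/(k+2)$ is
log-concave. With $\psi(k)=k(k+2)^2$ we claim that
\begin{equation}\label{moment}
\sum_k\psi(k)v(k)\le6a^3+14a^2+9a.
\end{equation}
This is clear if $a=0$. Otherwise let $u$ be the geometric
distribution on $\NN$ with mean $a$. Its second and third moments are
$2a^2+a$ and $6a^3+6a^2+a$, so the right hand side of \eqref{moment}
is $\sum\psi(k)u(k)$. Since $v/u$ is log-concave, the set where
$v>u$ is an interval $\{i,\dots,j\}$. Let $\psi_0$ be the affine
function that agrees with $\psi$ at $i$ and $j+1$. By the convexity
of $\psi$ we have $(\psi-\psi_0)(v-u)\le0$ on $\NN$. As
$\sum\psi_0(v-u)=0$, the claim follows.

From \eqref{var} and \eqref{moment} we obtain
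$$
6\sigma^2\le\epsilon\sum_k\psi(k)v(k)\le6\epsilon a(a+2)^2=6a(a+2),
$$
and so $\sigma^2+1/12\le(a+2)^2=\epsilon^{-2}$.

Finally let $\mathcal H$ be the entropy of $x$. The function
$\log\PP_\lambda(x=k)$ is concave and the mean of $x$ is the integer
$t$. So Jensen's inequality gives
$\log\PP_\lambda(x=t)\ge-\mathcal H$. Adding to $x$ an independent
variable, uniform on $[0,1]$, we get a density with differential
entropy $\mathcal H$ and variance $\sigma^2+1/12$. The Gaussian has
the largest entropy for a given variance \cite{CT}, whence
$e^{2\mathcal H}\le2\pi e(\sigma^2+1/12)\le2\pi e\,\epsilon^{-2}$.
Altogether $\PP_\lambda(x=t)\ge\epsilon/\sqrt{2\pi e}$.
\end{proof}

\section{The syzygies of $A_t$}\label{minors}

In this section $A=A_t(m,n)$, and subscripts denote graded
components. By \cite[3.3]{BC}, $A_q$ is the sum of the $M_\lambda$
for which $|\lambda|=tq$ and $\lambda$ has at most $q$ parts. In view
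of Lemma \ref{kernels}(1), $A_q$ consists of the elements of $R_q$
that are homogeneous of degree $tq$ in $X$. We give $A_q$ the inner
product inherited from $R_q$. In general this does not make $A$ a
Hermitian algebra, but Lemma \ref{Garland} allows any choice.

The following estimate for the multiplication by $t$-minors is the
link between Propositions \ref{eigen} and \ref{GT}. Let
$$
\Gamma=\sum_\nu\frac2{\nu_1-\nu_2+2}\,\Pi_\nu\in\End(R_2).
$$

\begin{lemma}\label{three}
For all $z\in A_1\tensor R_2$ one has
$\|\mu_{1,2}z\|^2\le\langle(1\tensor\Gamma)z,z\rangle$.
\end{lemma}

\begin{proof}
Since $A_1=M_{(t)}$, it is enough to show that
$F=\mu_{1,2}(\Pi_{(t)}\tensor\Gamma^{-1/2})$ has norm at most $1$. By
Lemma \ref{kernels}(3) and Pieri's formula, $FF^*$ acts on
$M_\lambda\subset R_3$ as
$$
\frac1{s_\lambda(1^3)}\sum_\nu(\nu_1-\nu_2+1)\,\frac{\nu_1-\nu_2+2}2,
$$
where $\lambda_1\ge\nu_1\ge\lambda_2\ge\nu_2\ge\lambda_3$ and
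$|\nu|=|\lambda|-t$. Set $a=\lambda_1-\lambda_2$,
$b=\lambda_2-\lambda_3$, and write $\nu=(\lambda_2+i,\lambda_2-j)$.
Then $0\le i\le a$, $0\le j\le b$, and $i-j$ is fixed. The sum of the
numbers
$$
\nu_1-\nu_2+1=(i+1)(j+1)-ij
$$
telescopes, and so it is at most $(a+1)(b+1)$. Moreover
$\nu_1-\nu_2+2\le a+b+2$. Since
$s_\lambda(1^3)=(a+1)(b+1)(a+b+2)/2$, all eigenvalues of $FF^*$ are
at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(a)]
There is nothing to show for $q\le4$. Let $q\ge5$, and let
$y\in Z_q(A)\subset Z_q(R)$. Write $y=\sum y_\lambda$ with
$y_\lambda\in A_1\tensor M_\lambda$. All $\lambda$ that occur satisfy
$|\lambda|=tq$. In this proof $\mu$, $T$ and $U$ refer to $R$, and
$D$ refers to $A$.

Set $z=(1\tensor\mu_{1,q-1}^*)y\in R_1\tensor R_1\tensor R_{q-1}$,
and let $\Pi'$ and $\Pi''$ denote $\Pi_{(t)}$ acting on the first and
on the second factor. Then $\Pi'z=z$. The map $\mu^*$ preserves the
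total degree in $X$, so $\Pi''z$ is the orthogonal projection of $z$
to $A_1\tensor A_1\tensor A_{q-1}$. In other words, $Dy=\Pi''z$. Now
\eqref{prob} with $a=1$ gives
\begin{equation}\label{first}
\|Dy\|^2=\sum_\lambda\PP_\lambda(x=t)\,\|y_\lambda\|^2.
\end{equation}
The projections $\Pi'$ and $\Pi''$ commute and are exchanged by
$\tau$. Therefore
\begin{equation}\label{second}
\langle\tau Dy,Dy\rangle=\langle\Pi''\Pi'\tau z,z\rangle
=\langle\Pi'\tau\Pi'z,z\rangle=\langle\tau z,z\rangle=\langle
Ty,y\rangle.
\end{equation}
Next we apply Lemma \ref{three} to the first two factors of
$(1\tensor\mu_{2,q-2}^*)y\in A_1\tensor R_2\tensor R_{q-2}$. Together
with \eqref{prob} for $a=2$ it yields
\begin{equation}\label{third}
\|Uy\|^2\le\sum_\lambda\EE_\lambda\Bigl(\frac2{g+2}\Bigr)\|y_\lambda\|^2.
\end{equation}
By \eqref{first}, \eqref{third} and Proposition \ref{GT} we have
$\|Uy\|^2\le2\sqrt{2\pi e}\,\|Dy\|^2$. Hence \eqref{second} and
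Proposition \ref{eigen}(2) imply
$$
\langle\tau Dy,Dy\rangle\le\frac{24\sqrt{2\pi
e}}{(q-1)(q-2)}\,\|Dy\|^2.
$$
Since $24\sqrt{2\pi e}<100$, Lemma \ref{Garland} finishes the proof.
\end{proof}

The lower bound comes from the Grassmannian of lines.

\begin{proposition}\label{lower}
Let $2\le t\le m$, $q\ge1$ and $p\ge\binom{q+1}2$. Then
$K_{p,q}(A_t(m,n))\ne0$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
By \cite[5.2]{BC}, $A_2(2,n')$ with $n'=n-t+2$ is a graded retract of
$A_t(m,n)$. As Koszul homology is functorial, it is enough to treat
$A_2(2,n')$. This algebra is defined by the $4\times4$ Pfaffians of a
generic alternating matrix, and its resolution is known (\cite{JPW},
\cite[Section 6.4]{We}): $K_{p,q}$ is the sum of the irreducible
$\GL_{n'}$-modules with highest weights
$$
(q+\alpha_1,\dots,q+\alpha_q,\,q,q,q,\,\alpha_1',\alpha_2',\dots),
$$
where $\alpha$ is a partition of $p-\binom{q+1}2$ with at most $q$
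parts and $q+3+\alpha_1\le n'$. Such an $\alpha$ exists if $n'$ is
large.
\end{proof}

The largest $q$ with $\binom{q+1}2\le p$ satisfies $(q+1)(q+2)>2p$,
and hence $q>\sqrt{2p}-3/2$. This proves Theorem \ref{main1}(b).

\section{Flag varieties and Schubert varieties}\label{flags}

Let $H$ be semisimple and simply connected. From now on $\lambda$ is
a nonzero dominant weight of $H$, and $V_\lambda$ is the
corresponding irreducible module. The homogeneous coordinate rings of
the flag varieties of $H$ are the algebras
$R(\lambda)=\bigoplus_qV_{q\lambda}$ with the Cartan multiplication.
We make $R(\lambda)$ Hermitian by an inner product on $V_\lambda$
that is invariant under a maximal compact subgroup.

Let $(\ ,\ )$ be the Killing form on weights and $\rho$ the half sum
of the positive roots. The Casimir operator $\Cas$ acts on $V_\nu$ as
$c(\nu)=(\nu,\nu+2\rho)$. We use two standard facts: $c(\xi)\le
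c(\nu)$ for every weight $\xi$ of $V_\nu$, and every highest weight
of $V_\nu\tensor V_{\nu'}$ is the sum of $\nu'$ and a weight of
$V_\nu$. The idea of squaring a sum of two-body operators in the next
proof is borrowed from work on spectral gaps, for example Caputo
\cite{Ca}.

\begin{proposition}\label{Casimir}
Suppose that $(\rho,\alpha)\le k(\lambda,\alpha)$ for all positive
roots $\alpha$ with $(\lambda,\alpha)>0$. Then for $q\ge2$ the
nontrivial eigenvalues of $R(\lambda)$ satisfy
$$
-\frac1q\le\theta<\frac{k+1}{q(q+k)}.
$$
\end{proposition}

\begin{proof}
Set $V=V_\lambda$. Since $T$ is equivariant, $\theta$ has a unit
eigenvector $y\in V\tensor V_{q\lambda}$ in an isotypic component of
highest weight $(q+1)\lambda-\beta$ with $\beta\ne0$. Then
$\lambda-\beta$ is a weight of $V$, and so $\beta$ is a sum of
positive roots not orthogonal to $\lambda$. It follows that
$(\lambda,\beta)>0$ and $(\rho,\beta)\le k(\lambda,\beta)$.

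The operator $h=\frac12(c(2\lambda)-\Cas)$ on $V\tensor V$ is
positive semidefinite, commutes with the exchange of factors, and
vanishes on $V_{2\lambda}$. Let $h_{ij}$ be $h$ acting on the factors
$i$ and $j$ of $V^{\tensor(q+1)}$. Then
$\Omega=\sum_{i<j}h_{ij}$ equals $\frac12(c((q+1)\lambda)-\Cas)$. On
the isotypic component of weight $(q+1)\lambda-\beta$ it is the
scalar
$$
\eta=b+(q-1)(\lambda,\beta),
$$
where
$$
b=\tfrac12\bigl(c(2\lambda)-c(2\lambda-\beta)\bigr)
=2(\lambda,\beta)+(\rho,\beta)-\tfrac12(\beta,\beta)<(k+2)(\lambda,\beta).
$$
If $V_{(q+1)\lambda-\beta}$ occurs in $V_\nu\tensor
V_{(q-1)\lambda}$, then $2\lambda-\beta$ is a weight of $V_\nu$, and
$c(\nu)\ge c(2\lambda-\beta)$. Thus $0\le h_{12}\le b$ on the
corresponding isotypic component of $V\tensor V\tensor
V_{(q-1)\lambda}$. In particular $b\ge0$ and $\eta>0$, and
\begin{equation}\label{ratio}
q-2+\frac b\eta<q-2+\frac{k+2}{q+k+1}=\frac{(q-1)(q+k)}{q+k+1}.
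\end{equation}

Let $y_i\in V^{\tensor(q+1)}$ arise from $y$ by moving the first
factor to position $i$. Then $\langle y_i,y_j\rangle=\theta$ for
$i\ne j$, and $h_{jl}y_i=0$ for $j,l\ne i$. Set $f=\sum y_i$ and
$s=1+q\theta$. The tensor $f$ is symmetric, $\langle f,y_1\rangle=s$,
and $\|f\|^2=(q+1)s$. This proves $\theta\ge-1/q$, and for the upper
bound we may assume that $s>0$. Since $h_{12}f=h_{12}(y_1+y_2)$ and
$y_1+y_2\in V\tensor V\tensor V_{(q-1)\lambda}$, we have
$\|h_{12}f\|^2\le b\langle h_{12}f,f\rangle$. By symmetry,
$$
\sum_{i<j}\|h_{ij}f\|^2\le b\eta\|f\|^2.
$$

Let $\Omega_i$ be the sum of the $h_{jl}$ with $j,l\ne i$. Then
$\sum\Omega_i=(q-1)\Omega$. In $\sum\Omega_i^2$ a product
$h_{jl}h_{j'l'}$ appears $q-1$, $q-2$ or $q-3$ times, according as
the two pairs are equal, share one index, or are disjoint. In the
last case the factors commute and the product is positive
semidefinite. Hence
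$\sum\Omega_i^2\le(q-2)\Omega^2+\sum_{i<j}h_{ij}^2$. Using the
symmetry of $f$ we obtain
$$
\langle\Omega_1f,f\rangle=(q-1)\eta s,\qquad
\|\Omega_1f\|^2\le\Bigl(q-2+\frac b\eta\Bigr)\eta^2s.
$$
As $\Omega_1y_1=0$, the first expression equals
$\langle\Omega_1f,f-sy_1\rangle$. Moreover
$\|f-sy_1\|^2=sq(1-\theta)$. The Cauchy--Schwarz inequality gives
$$
(q-1)^2\le\Bigl(q-2+\frac b\eta\Bigr)\,q\,(1-\theta).
$$
With \eqref{ratio} we conclude that
$$
1-\theta>\frac{(q-1)(q+k+1)}{q(q+k)}=1-\frac{k+1}{q(q+k)}.\qedhere
$$
\end{proof}

For a simple group one can take for $k$ the largest height of a
coroot, which is the Coxeter number minus $1$. So the algebras
$R(\lambda)$ of the exceptional groups have level at most $29$. In
the classical types we need bounds independent of the rank. We begin
with the spin and half-spin weights, which define the same family of
algebras.

\begin{proposition}\label{spinor}
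If $\omega$ is a spin or half-spin weight, then $R(\omega)$ has level
at most $2$.
\end{proposition}

\begin{proof}
Let $X$ now be a generic alternating $n\times n$ matrix. Then
$R(\omega)_1$ has the principal Pfaffians $\Pf_I$ of $X$ as an
orthonormal basis, $R(\omega)_q\subset\CC[X]$, and the unipotent
radical of a parabolic subgroup of $\operatorname{Spin}_{2n}$ acts by
translations. Furthermore $\CC[X]$ is multiplicity free under
$\GL_n$. The proof of the first equation in \eqref{theta} applies
without change, with the leading Pfaffian $\Pf_\ell$ of degree $\ell$
in place of $\delta_\ell$. So the nontrivial eigenvalues are
$(-1)^\ell n_{q,\ell}$, $1\le\ell\le n/2$, where $n_{q,\ell}$ is the
squared norm of $\Pf_\ell$ in $R(\omega)_q$.

Set $S_\ell=\sum_{|I|=2\ell}\Pf_I\tensor\Pf_I$. As in Lemma
\ref{kernels}, the symbol $(\sum_\ell S_\ell)^q$ is the sum of the
terms $S_\ell/n_{q,\ell}$ and of terms that belong to the other
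irreducible summands of $\CC[X]$. To both tensor factors we apply the
equivariant homomorphism $\CC[X]\to\bigwedge\CC^n$, $X_{ij}\mapsto
e_i\wedge e_j$. It annihilates the other summands and sends $\Pf_I$
to $(2\ell-1)!!\,e_I$. With $z=\sum_{i<j}(e_i\wedge
e_j)\tensor(e_i\wedge e_j)$, the image of $S_\ell$ is
$(2\ell-1)!!\,z^\ell/\ell!\ne0$, and that of $\sum S_\ell$ is
$(1-2z)^{-1/2}$. Comparison with the coefficients of $(1-2z)^{-q/2}$
gives
$$
n_{q,\ell}=\frac{1\cdot3\cdots(2\ell-1)}{q(q+2)\cdots(q+2\ell-2)}.
$$
So the nontrivial eigenvalues lie between $-1/q$ and $3/(q(q+2))$.
\end{proof}

The remaining cases are reached by a change of rings. For a graded
module $M$ over a standard graded algebra $R$ let
$\reg_RM=\sup\{j-i:\Tor_i^R(M,\CC)_j\ne0\}$. The next lemma is
standard.

\begin{lemma}\label{change}
Let $R\to B$ be a surjection of standard graded algebras with
$\reg_RB\le r$. If $K_{p,q}(B)\ne0$, then $K_{p',q'}(R)\ne0$ for some
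$p'\le p$ and $q'\ge q-r$.
\end{lemma}

\begin{proof}
The homology of the Koszul complex $\bigwedge R_1\tensor B$ contains
that of $\bigwedge B_1\tensor B$ as a direct summand. Replacing $B$
by its minimal $R$-free resolution, we get a spectral sequence that
converges to the former and starts from the spaces
$\Tor_i^R(B,\CC)_j\tensor K_{p',q'}(R)$. One of them with $i+p'=p$
and $j+p'+q'=p+q$ must be nonzero, and $j\le i+r$.
\end{proof}

We will use the following known results.
\begin{itemize}
\item[(i)] Segre products of Koszul algebras are Koszul. If modules
$M$ and $M'$ over Koszul algebras $R$ and $R'$ are generated in the
same degree and have linear resolutions, then $M\circ M'$ has a
linear resolution over $R\circ R'$ \cite[Chapter 3, Section 2]{PP}.
\item[(ii)] $R(\lambda)$ is Koszul, and the coordinate ring $B$ of a
Schubert variety satisfies $\reg_{R(\lambda)}B=0$. For dominant $\xi$
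the bigraded algebra $\bigoplus_{a,b}V_{a\lambda+b\xi}$ is Koszul as
well (\cite{Be}, \cite{IM}, \cite[Section 3.5]{BK}).
\item[(iii)] For dominant $\xi$ the module
$\bigoplus_{a\ge0}V_{a\lambda+\xi}$ has a linear resolution over
$R(\lambda)$. This follows from (ii) and Blum's theorem \cite{Bl}
that the strands of a bigraded Koszul algebra have linear
resolutions.
\end{itemize}

\begin{lemma}\label{diagonal}
For dominant weights $\lambda$ and $\xi$, the algebra
$R(\lambda+\xi)$ has regularity $0$ over $R(\lambda)\circ R(\xi)$.
\end{lemma}

\begin{proof}
These algebras have $\ZZ$-forms with free graded components that
commute with base change. By semicontinuity we may work in positive
characteristic. There we have Bezrukavnikov's criterion (\cite{Be},
\cite[Section 1.5]{BK}). Let $F$ be a projective variety with an
ample line bundle and $F'$ a closed subvariety. Suppose that every
power $F^d$ is Frobenius split compatibly with $F'\times F^{d-1}$ and
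with the diagonals of all pairs of adjacent factors. Then the section
ring of $F'$ has regularity $0$ over that of $F$.

Let $F$ be the product of the flag varieties defined by $\lambda$ and
$\xi$, and let $F'$ be the diagonal image of the full flag variety
$F_0$ of $H$. The variety $F_0^{2d}$ has a splitting compatible with
the diagonals of all pairs of adjacent factors \cite[Section
2.3]{BK}. Name its coordinates $u_d,\dots,u_1,v_1,\dots,v_d$, in this
order. The splitting is compatible with $\{u_1=v_1\}$ and with the
intersections $\{u_i=u_{i+1},\ v_i=v_{i+1}\}$. Its direct image on
$F^d$, where $(u_i,v_i)$ maps to the $i$-th factor, is the required
splitting.
\end{proof}

\begin{lemma}\label{isotropic}
Let $\omega$ be a fundamental weight in type $B$, $C$ or $D$ that is
not a spin or half-spin weight. Then $R(\omega)$ is a quotient of a
Pl\"ucker algebra $R$ with $\reg_RR(\omega)\le1$.
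\end{lemma}

\begin{proof}
$R(\omega)$ is the coordinate ring, in the Pl\"ucker embedding, of
the variety of isotropic $k$-dimensional subspaces of an orthogonal
or symplectic space $E$ with $2k\le\dim E$. Let $C=\CC^k$ and
$S=\Sym(E\tensor C)$, so that $R=S^{\SL(C)}$ is a Pl\"ucker algebra.
The isotropic $k$-tuples of vectors are defined by a space of
quadrics $Q=\Sym^2C$ or $Q=\bigwedge^2C$, and they form a reduced
complete intersection \cite[Sections 3 and 4]{SSW}. Taking invariants
in the Koszul complex, we obtain a resolution of $R(\omega)$ by the
$R$-modules $F_j=(\bigwedge^jQ\tensor S)^{\SL(C)}$. Here degree $q$
is the part on which $\GL(C)$ acts by $\det^q$.

A basis vector of $C$ occurs at most $j+1$ times in a product of $j$
distinct quadratic monomials. So every highest weight $\nu$ of
$\bigwedge^jQ$ has $\nu_1\le j+1$. By Cauchy's formula the summand of
$F_j$ belonging to $\nu$ vanishes in degrees $q<\nu_1$, and in degree
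$q\ge\nu_1$ it is the irreducible $\GL(E)$-module with highest weight
$(q-\nu_k,\dots,q-\nu_1)$. It is torsionfree, so $R$ acts by Cartan
multiplication. Thus it is one of the modules in (iii), generated in
degree $\nu_1$. It follows that $\reg_RF_j\le j+1$ for all $j$, and
therefore $\reg_RR(\omega)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By (ii) and Lemma \ref{change} it is enough to prove the inequalities
for $B=R(\lambda)$.

(c) For $q\ge2$, Proposition \ref{Casimir} and Lemma \ref{Garland}
give $p>q(q+k)/(k+1)>q$. If $P$ is a Borel subgroup, then
$\lambda-\rho$ is dominant and we can take $k=1$.

For (a) and (b) write $\lambda=\omega_1+\dots+\omega_r$ with
fundamental weights $\omega_i$, repetitions being allowed, and set
$B'=R(\omega_1)\circ\dots\circ R(\omega_r)$. One passes from $B'$ to
$R(\lambda)$ by merging two factors at a time, and each step has
regularity $0$ by Lemma \ref{diagonal} and (i). By Lemma \ref{change}
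we may therefore assume that $B=B'$.

(b) In type $A$ all factors of $B'$ are Pl\"ucker algebras. By
Proposition \ref{eigen} and Corollary \ref{level} we get
$q(q+1)\le2p$. The converse is the case $t=m$ of Proposition
\ref{lower}.

(a) Let $R^{(i)}$ be the Pl\"ucker algebra of Lemma \ref{isotropic}
if that lemma applies to $\omega_i$, and $R^{(i)}=R(\omega_i)$
otherwise. Set $R=R^{(1)}\circ\dots\circ R^{(r)}$. By Propositions
\ref{eigen}, \ref{Casimir} and \ref{spinor} every $R^{(i)}$ has level
at most $29$, and so has $R$.

Since $R^{(i)}$ is Koszul and $\reg_{R^{(i)}}R(\omega_i)\le1$, the
irrelevant ideal of $R(\omega_i)$ has a linear resolution over
$R^{(i)}$. By (i) the irrelevant ideal of $B'$ has a linear
resolution over $R$, and so $\reg_RB'\le1$. For $q\ge2$, Lemma
\ref{change} and Corollary \ref{level} now yield
$$
q^2\le(q-1)(q+28)\le30p.
$$
For $q\le1$ the inequality $q^2\le30p$ is trivial.
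\end{proof}

\begin{remark}
If $H$ has no exceptional factor, then the algebra $R$ in the last
proof has level at most $2$, and one obtains $q^2\le3p+1$.
\end{remark}

\begin{remark}
Characteristic $0$ enters through the positivity of inner products.
It cannot be omitted from Theorem \ref{main2}(b) and (c): in
characteristic $2$ the Pl\"ucker relations of $\Grass(2,8)$ have a
minimal syzygy that is not linear (Kurano \cite{Ku}).
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACI} L. L. Avramov, A. Conca, and S. B. Iyengar,
{\em Subadditivity of syzygies of Koszul algebras}, Math. Ann. 361
(2015), 511--534.

\bibitem{BW} E. Babson and V. Welker, {\em Homological algebra and
poset versions of the Garland method}, arXiv:2308.00972.

\bibitem{Be} R. Bezrukavnikov, {\em Koszul property and Frobenius
splitting of Schubert varieties}, arXiv:alg-geom/9502021.

\bibitem{Bl} S. Blum, {\em Subalgebras of bigraded Koszul algebras},
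J. Algebra 242 (2001), 795--809.

\bibitem{BK} M. Brion and S. Kumar, {\em Frobenius splitting methods
in geometry and representation theory}, Progr. Math. 231,
Birkh\"auser 2005.

\bibitem{BC} W. Bruns and A. Conca, {\em The variety of exterior
powers of linear maps}, J. Algebra 322 (2009), 2927--2949.

\bibitem{BCR} W. Bruns, A. Conca, and T. R\"omer, {\em Koszul
homology and syzygies of Veronese subalgebras}, Math. Ann. 351
(2011), 761--779.

\bibitem{BCV} W. Bruns, A. Conca, and M. Varbaro, {\em Relations
between the minors of a generic matrix}, Adv. Math. 244 (2013),
171--206.

\bibitem{Ca} P. Caputo, {\em On the spectral gap of the Kac walk and
other binary collision processes}, ALEA 4 (2008), 205--222.

\bibitem{CT} T. M. Cover and J. A. Thomas, {\em Elements of
information theory}, 2nd ed., Wiley 2006.

\bibitem{Da} D. E. Daykin, {\em A lattice is distributive iff
$|A||B|\le|A\vee B||A\wedge B|$}, Nanta Math. 10 (1977), 58--60.

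\bibitem{DDP} D. E. Daykin, J. W. Daykin, and M. S. Paterson, {\em On
log concavity for order-preserving maps of partial orders}, Discrete
Math. 50 (1984), 221--226.

\bibitem{EGHP} D. Eisenbud, M. Green, K. Hulek, and S. Popescu,
{\em Restricting linear syzygies: algebra and geometry}, Compos.
Math. 141 (2005), 1460--1478.

\bibitem{FK} J. Faraut and A. Kor\'anyi, {\em Function spaces and
reproducing kernels on bounded symmetric domains}, J. Funct. Anal. 88
(1990), 64--89.

\bibitem{Ga} H. Garland, {\em $p$-adic curvature and the cohomology
of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973),
375--423.

\bibitem{HPPRS} H. Huang, M. Perlman, C. Polini, C. Raicu, and A.
Sammartano, {\em Relations between the $2\times2$ minors of a generic
matrix}, Adv. Math. 386 (2021), 107807.

\bibitem{IM} S. P. Inamdar and V. B. Mehta, {\em Frobenius splitting
of Schubert varieties and linear syzygies}, Amer. J. Math. 116
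(1994), 1569--1586.

\bibitem{JPW} T. J\'ozefiak, P. Pragacz, and J. Weyman,
{\em Resolutions of determinantal varieties and tensor complexes
associated with symmetric and antisymmetric matrices}, Ast\'erisque
87--88 (1981), 109--189.

\bibitem{Ku} K. Kurano, {\em Relations on Pfaffians II: a
counterexample}, J. Math. Kyoto Univ. 31 (1991), 733--742.

\bibitem{Ma} L. Manivel, {\em On the syzygies of flag manifolds},
Proc. Amer. Math. Soc. 124 (1996), 2293--2299.

\bibitem{ORS} L. Oeding, C. Raicu, and S. V Sam, {\em On the
(non-)vanishing of syzygies of Segre embeddings}, Algebr. Geom. 6
(2019), 571--591.

\bibitem{PP} A. Polishchuk and L. Positselski, {\em Quadratic
algebras}, Univ. Lecture Ser. 37, Amer. Math. Soc. 2005.

\bibitem{SSW} S. V Sam, A. Snowden, and J. Weyman, {\em Homology of
Littlewood complexes}, Selecta Math. 19 (2013), 655--698.

\bibitem{Th} M. Thaddeus, {\em Complete collineations revisited},
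Math. Ann. 315 (1999), 469--495.

\bibitem{We} J. Weyman, {\em Cohomology of vector bundles and
syzygies}, Cambridge Tracts in Math. 149, Cambridge University Press
2003.

\end{thebibliography}
\end{document}
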